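\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{claim}{Claim}
\newtheorem{quest}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Sn}{\mathbb S^{n-1}}
\newcommand{\Hn}{\mathcal H^{n-1}}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ind}{ind}

\title[Fences without convexity]{Fences and sharp Poincar\'e--Sobolev inequalities without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Szeg\H{o}--Weinberger inequality for the $1$-Laplacian in the plane: among all bounded open sets of given area, only the disc maximizes the Neumann--Cheeger constant. This was known for convex sets and for centrosymmetric sets. In every dimension we prove that the ball is the optimal set for the Poincar\'e--Sobolev inequality for $BV$ functions with zero mean. In all sufficiently high dimensions we solve P\'olya's fencing problem for arbitrary bounded open sets. Finally, we prove the convex body isoperimetric conjecture for any fixed volume fraction, provided the dimension is large enough.
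\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the cheapest way of cutting a set in two, and with the sets for which this is most expensive. P\'olya \cite{P} asked which plane convex set of given area has the longest shortest area-bisecting curve, or \emph{fence}, and showed that among centrosymmetric sets the answer is the disc. Esposito, Ferone, Kawohl, Nitsch and Trombetti \cite{EFKNT} proved that the disc is the answer among all convex sets, and deduced its optimality for several functional inequalities. Their proof relies on convexity throughout: the shortest fences are single circular arcs, a maximizing set exists, and its boundary can be parametrized by means of its fences. Outside the convex class they treat only centrosymmetric sets.

The functional inequalities, however, make sense on any nonempty bounded open set $\Omega\subset\R^n$, $n\ge2$. We denote by $\Omega^\sharp$ the ball centered at the origin with the same measure as $\Omega$, and by $Per(G;\Omega)$ the perimeter of $G$ relative to $\Omega$. The relative isoperimetric constants of $\Omega$ are
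\[
\gamma_\alpha(\Omega)=\inf_{\substack{G\subset\Omega\\0<|G|<|\Omega|}}
\frac{Per(G;\Omega)}{\min\{|G|,|\Omega\setminus G|\}^\alpha},
\qquad \alpha\ge\frac{n-1}n .
\]
The number $\gamma_1(\Omega)$ is the Neumann--Cheeger constant. On Lipschitz domains it is the first nontrivial Neumann eigenvalue of the $1$-Laplacian, and the limit as $p\to1$ of the corresponding eigenvalue of the $p$-Laplacian (see \cite{MSS}). For $p=2$ that eigenvalue is maximized by the ball among all domains of given measure, by the work of Szeg\H{o} \cite{Sz} and Weinberger \cite{W}.

\begin{quest}\label{q1}
Does the ball maximize $\gamma_1$ among all open sets of given measure?
\end{quest}

Similarly, for $1\le q\le n/(n-1)$, let $I_q(\Omega)$ be the largest constant such that
\[
\|Df\|(\Omega)\ge I_q(\Omega)\,\|f-\bar f\|_{L^q(\Omega)},\qquad f\in BV(\Omega),
\]
where $\bar f$ is the mean value of $f$. The constant of the ball was found by Cianchi \cite{C1}.

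\begin{quest}\label{q2}
Does the ball maximize $I_q$ among all open sets of given measure?
\end{quest}

For plane convex sets both questions are answered by \cite{EFKNT}, where the second is traced to \cite[Problem 4]{BV} among other sources. Our first main result settles Question \ref{q1} in the plane, with no assumption on shape, topology or regularity.

\begin{theorem}\label{plane}
If $\Omega\subset\R^2$ is a bounded open set, then
\[
\gamma_1(\Omega)\le\gamma_1(\Omega^\sharp)=\frac4{\sqrt{\pi|\Omega|}} .
\]
Equality holds only if $\Omega$ is a disc, up to a set of measure zero.
\end{theorem}

For a convex set, $\gamma_1(\Omega)|\Omega|/2$ is the length of the shortest bisecting curve \cite{C}. Thus Theorem \ref{plane} contains the solution of P\'olya's problem given in \cite{EFKNT}, which we do not use.

Let us explain why averaging over the lines through a point, in the manner of P\'olya and Weinberger, is not enough. In general no point makes all these lines bisect $\Omega$. For a set close to a disc the imbalance costs a term of first order, while the average length gains only a term of second order. Bisecting chords do not help, because those of the Auerbach triangle are all too long \cite{A,EFKNT}. We use instead fences made of two half-lines with a moving vertex, and we select their motion by a fixed point argument.

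The remaining results are quantitative. Let $x_\Omega$ be the point which minimizes $z\mapsto\int_\Omega|x-z|\,dx$, and set
\[
\D(\Omega)=1-\frac{\int_\Omega|x-x_\Omega|^{-1}dx}{\int_{\Omega^\sharp}|x|^{-1}dx}.
\]
This deficit vanishes only for sets equivalent to balls. Indeed, as shown in Section \ref{notation},
\begin{equation}\label{asym}
\D(\Omega)\ge\frac{n-1}{4n^2}\left(\frac{|\Omega\triangle(x_\Omega+\Omega^\sharp)|}{|\Omega|}\right)^2 .
\end{equation}
Our second main result answers Question \ref{q2} in every dimension.

\begin{theorem}\label{mean}
If $\Omega\subset\R^n$, $n\ge2$, is a bounded open set and $1\le q\le n/(n-1)$, then
\[
I_q(\Omega)\le\Big(1-\frac{\D(\Omega)}8\Big)I_q(\Omega^\sharp).
\]
\end{theorem}

In high dimensions we can prescribe the measures of the two pieces exactly, and flat fences suffice. Below, $\sigma$ is the uniform probability measure on $\Sn$ and $\omega_k$ is the measure of the unit ball of $\R^k$.

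\begin{theorem}\label{high}
There are absolute constants $n_0$ and $c>0$ such that, for $n\ge n_0$ and every bounded open set $\Omega\subset\R^n$ with $|\Omega|=\omega_nr^n$,
\[
\int_{\Sn}\sup_{t\in\R}\Hn\big(\Omega\cap\{x\cdot u=t\}\big)\,d\sigma(u)
\le\big(1-c\,\D(\Omega)\big)\,\omega_{n-1}r^{n-1}.
\]
\end{theorem}

In particular, in these dimensions every set which is not equivalent to a ball has a bisecting hyperplane section smaller than the central section of $\Omega^\sharp$.

\begin{corollary}\label{cor}
Let either $n=2$ and $1/2\le\alpha\le1$, or $n\ge n_0$ and $\alpha\ge(n-1)/n$. Then $\gamma_\alpha(\Omega)\le\gamma_\alpha(\Omega^\sharp)$ for every bounded open set $\Omega\subset\R^n$. Equality holds only if $\Omega$ is a ball, up to a set of measure zero.
\end{corollary}

The same technique applies to unequal pieces. For $0<\theta<1$ put
\[
\mathcal P_\theta(\Omega)=\inf\{Per(G;\Omega):\ G\subset\Omega,\ |G|=\theta|\Omega|\}.
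\]
The convex body isoperimetric conjecture, attributed to Wichiramala, states that the ball maximizes $\mathcal P_\theta$ among convex bodies of given measure. We refer to \cite{WW} for planar cases and to \cite{BO} for numerical evidence in two and three dimensions.

\begin{theorem}\label{unequal}
For every $\eps\in(0,1/2)$ there are $n_\eps$ and $c_\eps>0$ such that, for $n\ge n_\eps$, every bounded open convex set $K\subset\R^n$ satisfies
\[
\mathcal P_\theta(K)\le\big(1-c_\eps\D(K)\big)\,\mathcal P_\theta(K^\sharp),
\qquad\eps\le\theta\le1-\eps .
\]
\end{theorem}

We do not settle Question \ref{q1} for $3\le n<n_0$, and we give no numerical value for $n_0$.

Section \ref{notation} fixes the normalization and collects what we need about the ball. The four theorems are proved in Sections \ref{s_plane}--\ref{s_unequal}. Sections \ref{s_plane}, \ref{s_mean} and \ref{s_high} are independent of one another, and each has its own auxiliary notation. Section \ref{last} contains the proof of Corollary \ref{cor} and some remarks.

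\section{Notation and preliminaries}\label{notation}

We denote by $B$ the unit ball and put $c_n=\omega_{n-1}/\omega_n$ and $\hat x=x/|x|$. After a dilation and a translation we assume that $|\Omega|=\omega_n$ and $x_\Omega=0$. Let $\mu$ and $\mu_0$ be the uniform probability measures on $\Omega$ and on $B$, and write $g=\D(\Omega)$. The minimality of $x_\Omega$ gives
\begin{equation}\label{center}
\int\hat x\,d\mu=0 .
\end{equation}
Since $\int|x|^{-1}d\mu_0=n/(n-1)$, we have
\begin{equation}\label{deficit}
g=1-\frac{n-1}n\int\frac{d\mu}{|x|}=\frac{n-1}n\int\Big|1-\frac1{|x|}\Big|\,d|\mu-\mu_0| .
\end{equation}
If $|\Omega\setminus B|=t\omega_n$, the last integral is smallest when $\Omega\setminus B$ and $B\setminus\Omega$ are shells adjacent to $\partial B$. Hence
$g\ge2-(1+t)^{1-1/n}-(1-t)^{1-1/n}\ge(n-1)t^2/n^2$, which is \eqref{asym}.

We shall use the solution of the relative isoperimetric problem in the ball \cite{BS}. For $\theta<1/2$ the infimum $\mathcal P_\theta(B)$ is attained by the intersection of $B$ with a ball whose boundary is orthogonal to $\partial B$. For $\theta=1/2$ it is attained by a half-ball. The constants in the next statement are known \cite{C1}, and we include a proof for completeness.

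\begin{proposition}\label{ball}
We have $\mathcal P_\theta(B)\ge\omega_{n-1}(4\theta(1-\theta))^{(n-1)/n}$. Consequently, for $\alpha\ge(n-1)/n$ and $1\le q\le n/(n-1)$,
\[
\gamma_\alpha(B)=\omega_{n-1}(2/\omega_n)^\alpha,\qquad I_q(B)=2\omega_{n-1}\omega_n^{-1/q}.
\]
\end{proposition}

\begin{proof}
Let the orthogonal ball have radius $\cot\tau$, with $0<\tau<\pi/2$. Put
\[
d=1-2\theta,\qquad y^{n-1}=(n-1)\int_0^\tau\sin^{n-2}s\,ds,\qquad k=y\cot\tau,
\]
so that $\mathcal P_\theta(B)=\omega_{n-1}k^{n-1}$. We must show that $k^n+d^2\ge1$, and equality holds in the limit at both ends of the interval. The derivative of the perimeter with respect to the enclosed measure is the mean curvature $(n-1)\tan\tau$. This gives
\[
(k^n+d^2)'=d'\Big(2d-\frac{ny}{2c_n}\Big),\qquad
d'=2nc_nJ_n\cos^{n-1}\tau,\qquad
y'=\big((n-1)J_{n-2}\big)^{-\frac{n-2}{n-1}},
\]
where
\[
J_j=\sin^{-j-1}\tau\int_0^\tau\sin^js\,ds=\int_0^1\frac{s^j\,ds}{\sqrt{1-s^2\sin^2\tau}}.
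\]
Each function $J_j\cos\tau$ decreases, and $n-1\ge1+\frac{n-2}{n-1}$. So $d'/y'$ decreases, and $d$ is a concave function of $y$ vanishing at $0$. Therefore $(k^n+d^2)'$ can change sign only from positive to negative, which proves the inequality.

The value of $\gamma_\alpha(B)$ follows from $4\theta(1-\theta)\ge2\min\{\theta,1-\theta\}$. By the coarea formula and Minkowski's inequality, $I_q$ can be computed on characteristic functions. If $\mu(G)=\theta$ and $1\le q\le2$, then
\begin{equation}\label{norms}
2\theta(1-\theta)\le\|\chi_G-\theta\|_{L^q(\mu)}\le\tfrac12\big(4\theta(1-\theta)\big)^{1/q},
\end{equation}
with equalities for $\theta=1/2$. This gives the value of $I_q(B)$.
\end{proof}

\section{Proof of Theorem \ref{plane}}\label{s_plane}

Throughout this section $|\Omega|=\pi$, and we assume that
\begin{equation}\label{hyp}
\gamma_1(\Omega)\ge4/\pi .
\end{equation}
We shall prove that $\Omega$ coincides almost everywhere with a unit disc. Being open, it is then contained in that disc, and a diameter shows that $\gamma_1(\Omega)\le4/\pi$. The theorem follows.

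Integrals with no indicated domain are taken over $\psi\in[0,2\pi]$. We write $e(\psi)=(\cos\psi,\sin\psi)$ and $e^\perp=e'$. A function $v$ is \emph{antiperiodic} if $v(\psi+\pi)=-v(\psi)$.

\subsection{A family of broken fences}

We use the odd functions
\[
S(t)=\max\{-1,\min\{5t,1\}\},\qquad\beta(t)=\tfrac58S(t),\qquad
\lambda(t)=\beta(t)\big(1+\min\{|t|,\tfrac35\}\big).
\]
The ratio $\lambda/S$ lies in $[\frac58,1]$, and in $[\frac34,1]$ when $|t|\ge\frac15$. For $|t|\le\frac15$ we have $|\lambda-\frac78S|=\frac{25}8|t|(\frac25-|t|)$. It follows that
\begin{equation}\label{lam}
\big|\lambda-\tfrac78S\big|\le\tfrac18,\qquad
\lambda^2+8\big(\lambda-\tfrac78S\big)^2\le\tfrac98S^2 .
\end{equation}

Let $\mathcal V$ be the set of antiperiodic Lipschitz functions $v$ with $|v'|\le4/\pi$. It is convex, and compact in the uniform norm. For $v\in\mathcal V$ put
\[
m(v)=\frac1\pi\int S(v)\,e\in\R^2,\qquad
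a(\psi)=-\frac12\int_\psi^{\psi+\pi}\lambda(v(s))\,ds .
\]
Thus $m(v)\cdot e$ is the first harmonic of $S(v)$, and $a$ is the antiperiodic primitive of $\lambda(v)$.

\begin{lemma}\label{apriori}
If $v\in\mathcal V$ and $m(v)=0$, then:
\begin{enumerate}[(a)]
\item $|a|\le5\pi/24$ and $\int a^2\le\frac18\int S(v)^2$;
\item every component of $\{|v|>1/5\}$ has length at most $7\pi/30$. In particular $|v|\le2/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $a'=\frac78S(v)+r$, so that $|r|\le1/8$. Since $m(v)=0$,
\[
\Big|\int_0^\pi S(v(\psi+s))\,ds\Big|\le\int_0^\pi\Big|1-\frac2{\sqrt3}\sin s\Big|\,ds=\frac\pi3 .
\]
Hence $|a|\le\frac78\cdot\frac\pi6+\frac\pi{16}=\frac{5\pi}{24}$. The function $a'$ has only odd harmonics, and its first harmonic is that of $r$. So $\int a^2\le\frac19\int a'^2+\frac89\int r^2$, and \eqref{lam} gives the second bound.

(b) Otherwise, after a translation in $\psi$, we have $v\ge1/5$ on $[-l,l]$ for some $l>7\pi/60$. Let $T$ be the $2\pi/3$-periodic function equal to $\frac23-\frac4\pi|\psi|$ on $[-\frac\pi3,\frac\pi3]$. Then $T\in\mathcal V$, $m(T)=0$ and $T(7\pi/60)=1/5$.

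On $[-\frac\pi3,\frac\pi3]$ the Lipschitz bound gives $v\ge\min\{\frac15,T+\delta\}$ for some $\delta>0$. So $S(v)\ge S(T)$ there, with strict inequality near $\pi/6$. Moreover
\begin{align*}
\int_{\pi/3}^{2\pi/3}S(v)\cos\psi\,d\psi
&=\int_0^{\pi/6}\big[S(v(\tfrac\pi2-s))-S(v(\tfrac\pi2+s))\big]\sin s\,ds\\
&\ge-\int_0^{\pi/6}\min\{2,40s/\pi\}\sin s\,ds=\int_{\pi/3}^{2\pi/3}S(T)\cos\psi\,d\psi .
\end{align*}
Thus $\int_{-\pi/3}^{2\pi/3}S(v)\cos\psi\,d\psi>0$. The integrand is $\pi$-periodic, so this contradicts $m(v)=0$. Finally, $|v|\le\frac15+\frac4\pi\cdot\frac{7\pi}{60}=\frac23$.
\end{proof}

We now attach a family of fences to each $v\in\mathcal V$ and $z_0\in\R^2$. Let $y$ be the antiperiodic solution, with no first harmonic, of
\[
y''+y=-\tfrac58\big(S(v)-m(v)\cdot e\big),
\]
and put $z=z_0+ye+y'e^\perp$. Then $z$ is a $\pi$-periodic $C^1$ curve, $z'=(y''+y)e^\perp$, and $|z-z_0|$ is bounded uniformly in $v$. Let $\tilde a$ be the truncation of $a$ at the levels $\pm2\pi/9$. Define
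\[
G_\psi=\{z(\psi)+te(\varphi):\ t>0,\ \ \psi+\tilde a(\psi)<\varphi<\psi+\pi-\tilde a(\psi)\},
\qquad d(\psi)=\frac2\pi|\Omega\cap G_\psi|-1 .
\]
The sectors $G_\psi$ and $G_{\psi+\pi}$ are complementary, so the imbalance $d$ is antiperiodic. It depends continuously on $(v,z_0,\psi)$.

\begin{lemma}\label{fixed}
There exist $v\in\mathcal V$ and $z_0\in\R^2$ such that
\[
m(v)=0\qquad\text{and}\qquad\frac\pi4\int v'd=\int|d| .
\]
\end{lemma}

\begin{proof}
Let $D_R$ be the closed disc of radius $R$ centered at the origin. To $(v,z_0)\in\mathcal V\times D_R$ we associate the set of pairs $(w,\zeta)$ such that $w$ maximizes $\int w'd$ over $\mathcal V$ and $\zeta$ maximizes $\zeta\cdot m(v)$ over $D_R$. These sets are nonempty and convex. The correspondence has closed graph, because uniform convergence in $\mathcal V$ implies weak$^*$ convergence of the derivatives. By the Kakutani--Fan--Glicksberg theorem \cite{G}, such a correspondence on a compact convex subset of a Banach space has a fixed point $(v,z_0)$.

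The function $\frac4\pi\sign d$ has a primitive in $\mathcal V$. Hence $v'=\frac4\pi\sign d$ almost everywhere on $\{d\ne0\}$, which is the second assertion.

Suppose that $m(v)\ne0$. Then $z_0=R\,m(v)/|m(v)|$, and after a rotation $z_0=Re(0)$. Since $2\pi/9<\pi/4$, for $R$ large enough (independently of $v$) the sector $G_\psi$ contains $\Omega$ for all $\psi\in[\frac\pi4,\frac{3\pi}4]$. So $v'=4/\pi$ on this interval, and the Lipschitz bound gives $v(\frac\pi2+s)>v(\frac\pi2-s)$ for $0<s<\frac\pi2$. Therefore
\[
m(v)\cdot e(0)=\frac2\pi\int_0^{\pi/2}\big[S(v(\tfrac\pi2-s))-S(v(\tfrac\pi2+s))\big]\sin s\,ds\le0 ,
\]
whereas $m(v)\cdot e(0)=|m(v)|>0$.
\end{proof}

From now on $(v,z_0)$ is given by Lemma \ref{fixed}. By Lemma \ref{apriori} we have $\tilde a=a$, $\cos a>0$ and $|v|\le2/3$. Also $z'=-\beta(v)e^\perp$.

\subsection{The area swept by the fences}

Put $\Psi(t,\psi)=z(\psi)+te(\psi+a(\psi))$ for $t\ge0$. The fence $\partial G_\psi$ consists of the half-lines $\Psi(\cdot,\psi)$ and $\Psi(\cdot,\psi+\pi)$. The Jacobian of $\Psi$, which is also the counterclockwise normal velocity of the half-line, is
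\[
J(t,\psi)=(1+\lambda(v))\,t-\beta(v)\cos a .
\]
We introduce the length and the flux
\[
L(\psi)=\int_0^\infty\chi_\Omega(\Psi(t,\psi))\,dt,\qquad
F(\psi)=\int_0^\infty\chi_\Omega(\Psi(t,\psi))\,J(t,\psi)\,dt .
\]

\begin{lemma}\label{sweep}
We have
\[
\int(1-v)F\le\pi+\frac1{16}\int\beta(v)^2-\int|d| .
\]
\end{lemma}

\begin{proof}
For $x$ not on the closed curve $z|_{[0,2\pi]}$, let $\ind(x)$ be the winding number of this curve around $x$. We first check that $\ind(x)\le0$; this is an instance of the index formula for hedgehogs \cite{MM}. Put $h=(x-z)\cdot e$. Since $z'\cdot e=0$, in complex notation $x-z=e^{i\psi}(h+ih')$. The curve $h+ih'$ crosses the imaginary axis only clockwise, and it does so at least twice because $h$ is antiperiodic. Its winding number around $0$ is therefore at most $-1$, and $\ind(x)\le0$.

For large $t$ the curve $\Psi(t,\cdot)$ winds once around every point of $\Omega$. The degree formula gives
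\[
\int F=\int_\Omega(1-\ind(x))\,dx\le\pi-\int_{\R^2}\ind(x)\,dx
=\pi-\frac12\int y(y''+y).
\]
Let $\beta_k$ be the $k$-th harmonic of $\beta(v)$. Only odd $k\ge3$ occur, and $y=\sum\beta_k/(k^2-1)$. Hence, by a Fourier estimate like the one in \cite[Section 3.3]{EFKNT},
\begin{equation}\label{totalflux}
\int F\le\pi+\frac12\sum_{k\ge3}\frac1{k^2-1}\int\beta_k^2\le\pi+\frac1{16}\int\beta(v)^2 .
\end{equation}

Next, $\frac\pi2d'(\psi)=F(\psi+\pi)-F(\psi)$ in the sense of distributions. This is the transport formula when $\chi_\Omega$ is replaced by a continuous function with compact support, and it follows for $\chi_\Omega$ by approximation from below. As $v$ is antiperiodic,
\[
\int vF=\frac12\int v\,\big(F-F(\cdot+\pi)\big)=\frac\pi4\int v'd=\int|d| .
\]
We subtract this from \eqref{totalflux}.
\end{proof}

For $|t|\le2/3$ define
\[
p(t)=\begin{cases}
\dfrac{\big(1+\beta(t)(1-t)\big)^2}{(1-t)(1+\lambda(t))}&\text{if }t>-3/5,\\[2mm]
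0&\text{if }t\le-3/5,
\end{cases}
\qquad Q(t)=\frac{p(t)+p(-t)}2 .
\]

\begin{proposition}\label{upper}
Under assumption \eqref{hyp},
\[
\int\big(2\cos a-1-Q(v)\cos^2a\big)\le\frac18\int\beta(v)^2 .
\]
\end{proposition}

\begin{proof}
Assumption \eqref{hyp}, applied to $\Omega\cap G_\psi$, gives $L(\psi)+L(\psi+\pi)\ge2(1-|d(\psi)|)$. Since $\cos a$ is $\pi$-periodic and $0<\cos a\le1$,
\begin{equation}\label{long}
\int L\cos a\ge\int\cos a-\int|d| .
\end{equation}
A subset of $(0,\infty)$ of measure $L$ has first moment at least $L^2/2$, and $1+\lambda\ge0$. Hence
\begin{align*}
L\cos a-(1-v)F&\le\big(1+\beta(v)(1-v)\big)L\cos a-\tfrac12(1-v)(1+\lambda(v))L^2\\
&\le\tfrac12\,p(v)\cos^2a .
\end{align*}
For $v>-3/5$ the last step is a maximization in $L$. For $v\le-3/5$ we have $1+\lambda(v)=0$ and $1+\beta(v)(1-v)\le0$.

We integrate and use \eqref{long} and Lemma \ref{sweep}. The terms $\int|d|$ cancel, and we obtain
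\[
\int\cos a-\pi-\frac1{16}\int\beta(v)^2\le\frac12\int p(v)\cos^2a=\frac12\int Q(v)\cos^2a .
\]
This is the assertion.
\end{proof}

\subsection{A one-dimensional inequality}

The function $1-Q$ is negative near $\pm2/3$. The next lemma shows that $v$ cannot stay there long enough for this to matter.

\begin{lemma}\label{lower}
We have $Q\ge7/8$ on $[-\frac23,\frac23]$. Moreover, if $v\in\mathcal V$ and $m(v)=0$, then
\[
\int(1-Q(v))\ge\frac1{13}\int S(v)^2 .
\]
\end{lemma}

\begin{proof}
The function $Q$ is even and continuous. For $0\le t\le3/5$ and $\beta=\beta(t)$ we have $p(-t)=\frac1{1+t}-\beta$, and therefore
\[
1-Q(t)=\frac{\beta t}{1-t}\cdot\frac{1+\beta-\beta t}{1+\beta+\beta t}-\frac{t^2}{1-t^2}.
\]
The second factor of the product lies between $1-t$ and $1$. For $t\le1/5$ we have $\beta=25t/8$, so
\begin{equation}\label{small}
\frac{S(t)^2}{12}=\Big(\frac{25}8-\frac{25}{24}\Big)t^2\le1-Q(t)\le\Big(\frac{125}{32}-1\Big)t^2<\frac18 .
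\end{equation}
For larger $t$,
\[
Q(t)=\begin{cases}
-\dfrac58+\dfrac2{9(1-t)}+\dfrac1{2(1+t)}+\dfrac{845}{72(13+5t)}&\text{on }[\frac15,\frac35],\\[3mm]
\dfrac1{4(1-t)}+\dfrac5{16}+\dfrac{25(1-t)}{256}&\text{on }[\frac35,\frac23].
\end{cases}
\]
Thus $Q$ is convex on the first interval and increasing on the second. Since $Q(\frac7{20})>0.882$ and $|Q'(\frac7{20})|<0.02$, the tangent at $7/20$ shows that $Q>7/8$ on the first interval, and hence on both.

Put $\Sigma=\frac{12}{13}-Q$ on $[\frac15,\frac23]$. We have $Q(\frac15)=\frac{305}{336}<\frac{12}{13}<\frac{125}{128}=Q(\frac35)$. So $\Sigma$ has a single zero $t_1$, is positive before $t_1$ and decreases after it. Furthermore
\begin{align*}
\int_{1/5}^{2/3}Q\,dt
&=-\frac14+\frac29\log2+\frac12\log\frac43+\frac{169}{72}\log\frac87
+\frac14\log\frac65+\frac1{48}+\frac{11}{4608}\\
&=0.4301\ldots<\frac{28}{65}=0.4307\ldots,
\end{align*}
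which means that $\int_{1/5}^{2/3}\Sigma\,dt>0$.

In view of \eqref{small}, it suffices to prove that $\int_U\Sigma(|v|)\,d\psi\ge0$ for every component $U$ of $\{|v|>1/5\}$. This is clear if $|v|\le t_1$ on $U$. Otherwise $|v|$ goes from $1/5$ to $t_1$ and back with speed at most $4/\pi$, so that
\[
\int_U\Sigma_+(|v|)\,d\psi\ge\frac\pi2\int_{1/5}^{t_1}\Sigma\,dt .
\]
On the other hand $|v(\psi)|\le\frac15+\frac4\pi\operatorname{dist}(\psi,\partial U)$ on $U$, the negative part $\Sigma_-$ is nondecreasing, and $|U|\le7\pi/30$ by Lemma \ref{apriori}. Hence
\[
\int_U\Sigma_-(|v|)\,d\psi\le\frac\pi2\int_{t_1}^{2/3}\Sigma_-\,dt .
\]
Subtracting the two estimates completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
By Lemma \ref{apriori}, $\cos a\ge\cos\frac{5\pi}{24}>\frac{11}{14}$. Since $1-Q\le1/8$,
\begin{align*}
(1-Q(v))-\big(2\cos a-1-Q(v)\cos^2a\big)&=(1-Q(v))\sin^2a+(1-\cos a)^2\\
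&\le\tfrac18(1-\cos a)(9-7\cos a)\le\tfrac7{32}a^2 .
\end{align*}
Lemma \ref{lower}, Proposition \ref{upper} and Lemma \ref{apriori} now give
\[
\frac1{13}\int S(v)^2\le\frac18\int\beta(v)^2+\frac7{32}\int a^2\le\frac{39}{512}\int S(v)^2 .
\]
As $13\cdot39<512$, we conclude that $v\equiv0$. Then $a\equiv0$ and $z\equiv z_0$, and $d\equiv0$ by Lemma \ref{fixed}. Polar coordinates about $z_0$ and \eqref{long} yield
\[
\pi=\int F\ge\int\frac{L^2}2\ge\int\Big(L-\frac12\Big)\ge\pi .
\]
Therefore almost every half-line from $z_0$ meets $\Omega$, up to a null set, in its initial segment of length $1$.
\end{proof}

\section{Proof of Theorem \ref{mean}}\label{s_mean}

With the mean value normalization an imbalance costs only a term of second order, and hyperplanes through $x_\Omega=0$ suffice. For $u\in\Sn$ put
\[
P(u)=\frac{\Hn(\Omega\cap u^\perp)}{\omega_{n-1}},\qquad
b(u)=\frac1{\omega_{n-1}}\int_{\Omega\cap u^\perp}x\,d\Hn,\qquad
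d(u)=\int\sign(x\cdot u)\,d\mu .
\]
As in Lemma \ref{sweep}, the transport formula shows that the spherical gradient of $d$ is $\nabla d=2c_nb$. Polar coordinates give, for $f\ge0$,
\begin{equation}\label{polar}
\frac1{\omega_{n-1}}\int_{\Sn}\int_{\Omega\cap u^\perp}f\,d\Hn\,d\sigma=\frac{n-1}n\int\frac{f(x)}{|x|}\,d\mu .
\end{equation}
In particular $\int P\,d\sigma=1-g$.

\begin{lemma}\label{ellipsoid}
For every measurable tangent field $\eta$ on $\Sn$ with $|\eta|\le1$,
\[
\int\big(P\sqrt{1-|\eta|^2}+b\cdot\eta\big)\,d\sigma\le1 .
\]
\end{lemma}

\begin{proof}
By approximation we may assume $|\eta|<1$. Fix $u$ and put $\rho=\sqrt{1-|\eta(u)|^2}$. The set $\{x\in u^\perp:|x|-x\cdot\eta<t\}$ is an ellipsoid of measure $\omega_{n-1}t^{n-1}\rho^{-n}$. Hence
\[
\int_{\Omega\cap u^\perp}(\rho-|x|+x\cdot\eta)\,d\Hn
\le\int_{u^\perp}(\rho-|x|+x\cdot\eta)_+\,d\Hn=\frac{\omega_{n-1}}n .
\]
We integrate in $u$ and use \eqref{polar} with $f=|x|$.
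\end{proof}

\begin{lemma}\label{field}
Let $\delta=\int d^2\,d\sigma$. There is a tangent field $\eta$ such that
\[
|\eta|\le1,\qquad\int b\cdot\eta\,d\sigma=2\delta,\qquad\int|\eta|^2d\sigma\le\frac67\,\delta .
\]
\end{lemma}

\begin{proof}
Let $w$ solve $-\Delta w=d$ on $\Sn$, and put $\eta=4c_n\nabla w$. Then
$\int b\cdot\eta\,d\sigma=2\int\nabla d\cdot\nabla w\,d\sigma=2\delta$.

The function $d$ is odd, and by \eqref{center} it has no harmonic of degree one. The eigenvalue of degree three is $3(n+1)$, and $c_n^2\le(n+1)/(2\pi)$ by the log-convexity of the Gamma function. Thus
\[
\int|\eta|^2d\sigma\le\frac{16c_n^2}{3(n+1)}\,\delta\le\frac8{3\pi}\,\delta\le\frac67\,\delta .
\]

For fixed $\hat x$, the zonal solution of $-\Delta w_x=\sign(\hat x\cdot u)$ has gradient $A(\hat x\cdot u)\,(\hat x-(\hat x\cdot u)u)$, where
\[
A(t)=(1-t^2)^{-\frac{n-1}2}\int_{|t|}^1(1-s^2)^{\frac{n-3}2}ds
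=\int_0^1\frac{s^{n-2}\,ds}{\sqrt{1-(1-t^2)s^2}} .
\]
So $\frac1{n-1}=A(1)\le A\le A(0)=\frac n{2(n-1)c_n}$. Since $2c_n\ge1$, it follows that $|4c_nA-\frac{n+1}{n-1}|\le1$. Using \eqref{center} again,
\[
\eta(u)=\int\Big(4c_nA(\hat x\cdot u)-\frac{n+1}{n-1}\Big)\big(\hat x-(\hat x\cdot u)u\big)\,d\mu ,
\]
and hence $|\eta|\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mean}]
Let $\kappa=I_q(\Omega)/I_q(B)$. Testing with half-spaces, Proposition \ref{ball} and \eqref{norms} give $P\ge\kappa(1-d^2)$. By the two lemmas,
\[
\kappa\Big(1-\frac{13}7\delta\Big)\le\kappa\int(1-d^2)(1-|\eta|^2)\,d\sigma\le1-2\delta .
\]
The middle term is nonnegative, so $\delta\le1/2$. It follows that $\kappa\le1-\delta/7$. Therefore
\[
1-g=\int P\,d\sigma\ge\kappa-\delta\ge\kappa-7(1-\kappa),
\]
that is, $\kappa\le1-g/8$.
\end{proof}

\section{Proof of Theorem \ref{high}}\label{s_high}

We carry along a curvature parameter $a\in[0,A]$, which is needed only in the next section. For Theorem \ref{high} one takes $a=A=0$. The constants $c,C>0$ depend only on $A$, we assume $n\ge200$, and $\|\cdot\|_q$ is the norm of $L^q(\sigma)$. Put
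\[
Z_u(x)=\sqrt n\,x\cdot u-\frac a2(|x|^2-1).
\]
Let $p_u$ be the density of $Z_u$ under $\mu$, and let $F_u(s)=\mu(Z_u>s)$. The corresponding functions $p_0,F_0$ for $\mu_0$ do not depend on $u$.

We denote by $\phi$ the standard Gaussian density, by $f_n$ the density of $\sqrt n\,u_1$ under $\sigma$, and by $j_n$ the characteristic function of $\sqrt n\,u_1$. The function $f_n(s)$ is proportional to $(1-s^2/n)_+^{(n-3)/2}$. It converges to $\phi$ in $L^1$, and its derivative of order $48$ is bounded by $C(1+|s|)^{48}e^{-s^2/4}$. Hence
\begin{equation}\label{jn}
|j_n(s)|\le C|s|^{-48},\qquad\sup_s|j_n(s)-e^{-s^2/2}|\to0\quad\text{as }n\to\infty .
\end{equation}

\subsection{Fluctuations of the sections}

The first lemma combines \eqref{deficit} with second order concentration on the sphere, an idea due to Bobkov, Chistyakov and G\"otze \cite{BCG}.

\begin{lemma}\label{second}
If $f\in C^2(\overline B)$ and the Hilbert--Schmidt norm of $D^2f$ is at most $1$ on $\overline B$, then
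\[
\Big|\int f(\hat x)\,d(\mu-\mu_0)\Big|\le C\big(g+\sqrt{g/n}\big).
\]
\end{lemma}

\begin{proof}
By \eqref{center} we may subtract an affine function and assume that $f$ and its Euclidean gradient have zero mean on $\Sn$. Then $|f|\le4$ on $\Sn$. We use the following consequence of the logarithmic Sobolev inequality \cite{AS}: for Lipschitz functions $h$ on $\Sn$,
\[
\Big\|h-\int h\,d\sigma\Big\|_q\le C\sqrt{q/n}\,\|\nabla h\|_q,\qquad q\ge2 .
\]
Applied to the functions $\partial_if$, it gives $\|\nabla f\|_2\le C/\sqrt n$. Applied to the $1$-Lipschitz function $|\nabla f|$, and then to $f$, it gives $\|\nabla f\|_q\le C\sqrt{q/n}$ and $\|f\|_q\le Cq/n$. So there is $c\in(0,1/8]$ such that $\int f^2e^{2cn|f|}d\sigma\le C/n^2$.

Let $v=tf$ with $|t|\le c$, so that $|v|\le1/2$ on $\Sn$. Bounding the integral along each ray by the integral of the positive part, we find
\[
\frac{n-1}n\int\Big(\frac1{|x|}-1+v(\hat x)\Big)d\mu
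\le\frac1n\int(1-v)^{1-n}d\sigma\le\frac1n+n\int v^2e^{2n|v|}d\sigma .
\]
By \eqref{deficit} this implies $t\int f(\hat x)\,d\mu\le2g+Ct^2/n$. It remains to choose $t=\pm\min\{c,\sqrt{ng}\}$.
\end{proof}

We control all parallel sections at once through the Fourier transform, as is customary for the Radon transform (see \cite{OS}).

\begin{proposition}\label{fluct}
We have
\begin{equation}\label{decay}
\Big\|\int e^{i\zeta Z_u}d\mu\Big\|_2\le C(1+|\zeta|)^{-24},\qquad\zeta\in\R,
\end{equation}
so that $p_u\in C^2(\R)$ for almost every $u$. Moreover the function
\[
R(u)=\sup_{\R}|p_u-p_0|+\sup_{\R}|p_u'-p_0'|+|F_u(a)-F_0(a)|
\]
satisfies $\|R\|_2^2\le Cg\sqrt{g+1/n}$.
\end{proposition}

\begin{proof}
Put $\nu=\mu-\mu_0$, $\eta=g+\sqrt{g/n}$, $M=\min\{1,ng\}$ and $N(\zeta)=\|\int e^{i\zeta Z_u}d\nu\|_2$.

\begin{claim}
Inequality \eqref{decay} holds, and $N(\zeta)\le C|\zeta|^{-24}\sqrt M$.
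\end{claim}

Let $\mathcal E(E)=\omega_n^{-2}\int_E\int_E|x-y|^{-48}dx\,dy$. If $|h|\le\chi_E/\omega_n$, expanding the square and using \eqref{jn} gives
\[
\Big\|\int e^{i\zeta Z_u}h\,dx\Big\|_2^2\le C|\zeta|^{-48}\mathcal E(E).
\]
If $|E|\le2\omega_n$, replacing $E$ in the inner integral by a ball of the same measure centered at the singularity shows that $\mathcal E(E)\le C|E|/\omega_n$. This proves \eqref{decay}, and the bound on $N$ when $M=1$.

Split $\Omega\triangle B$ into the part $E_1$ where $||x|-1|\le1/n$ and the rest $E_2$. By \eqref{deficit} we have $|E_2|\le Cng\,\omega_n$, so $\mathcal E(E_2)\le Cng$. The mean of $|x-y|^{-48}$ over $|y|=r$ is radial and superharmonic in $x$, and hence at most $r^{-48}$. By symmetry we may restrict the integral defining $\mathcal E(E_1)$ to $||y|-1|\le||x|-1|$, at the cost of a factor $2$. Thus
\[
\mathcal E(E_1)\le\frac{Cn}{\omega_n}\int_{E_1}\big||x|-1\big|\,dx\le Cng ,
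\]
and the claim follows from the triangle inequality.

\begin{claim}
We have $N(\zeta)\le C(1+\zeta^4)\eta$.
\end{claim}

Observe that $\|Z_u(x)-Z_u(\hat x)\|_2\le C||x|-1|$ for $|x|\le2$. If $|\chi|\le1$ and $\chi$ has Lipschitz constant $\Lambda$, then \eqref{deficit} gives
\begin{equation}\label{radial}
\Big\|\int\big[\chi(Z_u(x))-\chi(\sqrt n\,\hat x\cdot u)\big]d\nu\Big\|_2
\le C(1+\Lambda)\int\Big|1-\frac1{|x|}\Big|\,d|\nu|\le C(1+\Lambda)g .
\end{equation}
Now let $\|w\|_2=1$ and $h(x)=\int w(u)e^{i\zeta\sqrt n\,x\cdot u}d\sigma$. For a vector $\xi$ and a symmetric matrix $T$ one has
\[
\|\sqrt n\,u\cdot\xi\|_2=|\xi|,\qquad\|n\,u\cdot Tu-\operatorname{tr}T\|_2\le\sqrt2\,|T|_{HS}.
\]
Therefore $|h|\le1$, $|\nabla h|\le|\zeta|$ and $|D^2h+\zeta^2h\,\mathrm{Id}|_{HS}\le\sqrt2\,\zeta^2$. The function $f=e^{\zeta^2(|x|^2-1)/2}h$ agrees with $h$ on $\Sn$, and on $\overline B$ it satisfies $|D^2f|_{HS}\le\sqrt2\zeta^2+2|\zeta|^3+\zeta^4$. We apply Lemma \ref{second} to its real and imaginary parts and take the supremum over $w$:
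\begin{equation}\label{angular}
\Big\|\int e^{i\zeta\sqrt n\,\hat x\cdot u}d\nu\Big\|_2\le C(\zeta^2+\zeta^4)\eta .
\end{equation}
Together with \eqref{radial}, this proves the claim.

\medskip
Note that $\eta\le C\sqrt M$. A weighted geometric mean of the two claims gives
$N(\zeta)\le C(1+|\zeta|)^{-3}\eta^{3/4}M^{1/8}$. By Fourier inversion, the first two terms of $R$ have $L^2$ norm at most $C\eta^{3/4}M^{1/8}$.

For the third term take
\[
\chi(s)=\int_{-\infty}^{s-a}\phi(t)\,dt=\frac12+\frac1\pi\int_0^\infty\sin(\zeta(s-a))\,e^{-\zeta^2/2}\,\frac{d\zeta}\zeta .
\]
Then $F_u(a)-F_0(a)$ differs from $\int\chi(Z_u)\,d\nu$ by at most $C\sup|p_u-p_0|$. By \eqref{radial} and \eqref{angular}, this integral has $L^2$ norm at most $C\eta$. Hence $\|R\|_2^2\le C\eta^{3/2}M^{1/4}$. Considering separately $g\ge1/n$ and $g<1/n$, we see that this is at most $Cg\sqrt{g+1/n}$.
\end{proof}

We record three further facts. First, by \eqref{jn}, \eqref{decay} and dominated convergence, $p_0\to\phi$ and $f_n\to\phi$ in $C^2(\R)$ as $n\to\infty$, uniformly in $a$. Second,
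\begin{equation}\label{avg}
\int p_u(s)\,d\sigma=\int f_n\Big(\frac{s+a(|x|^2-1)/2}{|x|}\Big)\frac{d\mu}{|x|}\qquad\text{for every }s,
\end{equation}
since both sides are continuous densities of the same random variable. Third, $|\nabla Z_u|^2=n+a^2-2as$ on $\{Z_u=s\}$. So for almost every $u$, and every $s$ for which this quantity is positive,
\begin{equation}\label{area}
\Hn(\Omega\cap\{Z_u=s\})\le\omega_n\sqrt{n+a^2-2as}\;p_u(s).
\end{equation}
Indeed, equality holds for almost every $s$ by the coarea formula, and the left-hand side is lower semicontinuous in $s$ because $\Omega$ is open. For the ball, equality holds at $s=a$.

\subsection{Sets far from a ball}

Let $X,X'$ be independent random points with law $\mu$.

\begin{lemma}\label{shell}
Consider a sequence of sets, normalized as above, in dimensions $n\to\infty$. If $|X-X'|\to\sqrt2$ in probability, then $g\to0$.
\end{lemma}

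\begin{proof}
Fix $t\in(0,1)$. With probability tending to $1$ we have $|X'|^2\ge1-t/2$ and $|X-X'|^2\le2+t/2$; the first statement follows from $\mu(|x|<r)\le r^n$. If in addition $|X|\ge1+t$, then
\[
\hat X\cdot\hat X'\ge1-\frac{|X-X'|^2}{|X|^2+|X'|^2}\ge\frac t4 .
\]
By \eqref{center}, $0=\E\big[\hat X\cdot\hat X'\,\chi_{\{|X|\ge1+t\}}\big]\ge\frac t4\,\mu(|x|\ge1+t)-o(1)$. So $\mu(|x|\ge1+t)\to0$ for every $t$, and \eqref{deficit} gives $g\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{high}]
Let $a=0$. By \eqref{area} it suffices to show that
\[
\int\sup_{\R}p_u\,d\sigma\le(1-cg)\,p_0(0).
\]
We have $p_0(s)=p_0(0)(1-s^2/n)_+^{(n-1)/2}\le p_0(0)-c\min\{s^2,1\}$. Hence
\[
p_u(s)-p_u(0)\le-c\min\{s^2,1\}+2R(u)\min\{|s|,1\}\le CR(u)^2 .
\]
By \eqref{avg} and \eqref{deficit}, $\int p_u(0)\,d\sigma=(1-g)p_0(0)$. Proposition \ref{fluct} now gives
\[
\int\sup_{\R}p_u\,d\sigma\le(1-g)p_0(0)+Cg\sqrt{g+1/n}\le(1-g/2)\,p_0(0),
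\]
provided that $g\le g_0$ and $n\ge1/g_0$, where $g_0>0$ is an absolute constant.

If the theorem were false, there would therefore be a sequence of sets with $n\to\infty$, $g\ge g_0$ and $\liminf\int\sup p_u\,d\sigma\ge\phi(0)$. By the Riesz rearrangement inequality, the probability that $|X-X'|<t$ is largest for the ball, and for the ball it tends to $0$ if $t<\sqrt2$. So, along a subsequence, $|X-X'|$ converges in law to a random variable $T$ with values in $[\sqrt2,\infty]$. By Fourier inversion, \eqref{jn} and \eqref{decay},
\[
\int\sup_{\R}p_u\,d\sigma\le\frac1{2\pi}\int_\R\big(\E\,j_n(\zeta|X-X'|)\big)^{1/2}d\zeta
\longrightarrow\frac1{2\pi}\int_\R\big(\E\,e^{-\zeta^2T^2/2}\big)^{1/2}d\zeta .
\]
The limit is smaller than $\phi(0)$ unless $T=\sqrt2$ almost surely. Lemma \ref{shell} then gives $g\to0$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{unequal}}\label{s_unequal}

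We keep the notation of Section \ref{s_high}, with $\Omega=K$, and write $\Phi(s)=\int_s^\infty\phi$. We may assume $\eps\le\theta\le1/2$. Constants now depend on $\eps$, and $n$ is large.

Choose $a\in[0,\sqrt n)$ so that $B\cap\{Z_u>a\}$ has measure $\theta\omega_n$. The surface
\[
\{Z_u=a\}=\{2\sqrt n\,x\cdot u=a(1+|x|^2)\}
\]
is a sphere or a hyperplane orthogonal to $\partial B$, so this set attains $\mathcal P_\theta(B)$. It is contained in $\{\sqrt n\,\hat x\cdot u>a\}$, and Chebyshev's inequality gives $a\le A:=\eps^{-1/2}$.

For $|s-a|\le1$ put
\[
\ell(s)=\sqrt{1+(a^2-2as)/n},\qquad\mathcal L_u(s)=\ell(s)p_u(s)-H\big(F_u(s)-\theta\big),
\]
and define $\mathcal L_0$ in the same way. The number $H$ is chosen so that $\mathcal L_0'(a)=0$. Then $H-a\to0$ as $n\to\infty$, uniformly in $a$, and $\mathcal P_\theta(B)=\sqrt n\,\omega_n\mathcal L_0(a)$.

\setcounter{claim}{0}
\begin{claim}
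For almost every $u$ we have $\mathcal P_\theta(K)\le\sqrt n\,\omega_n\big(\mathcal L_u(a)+CR(u)^2\big)$.
\end{claim}

Suppose that $R(u)$ is below a suitable constant $r_0>0$. Then $p_u\ge c$ on $[a-1,a+1]$, so $F_u(s)=\theta$ for some $s$ with $|s-a|\le CR(u)$. Between $a$ and $s$ we have $|\mathcal L_u'|\le|\mathcal L_0'|+CR(u)\le CR(u)$, and the claim follows from \eqref{area}. If $R(u)\ge r_0$, the claim holds with a larger $C$. Indeed $\mathcal L_u(a)\ge-C$, while $\mathcal P_\theta(K)\le\omega_{n-1}\le C\sqrt n\,\omega_n$ by Theorem \ref{high}.

\begin{claim}
We have $\int\mathcal L_u(a)\,d\sigma\le\mathcal L_0(a)-cg$.
\end{claim}

By \eqref{avg}, $\int\mathcal L_u(a)\,d\sigma-\mathcal L_0(a)=\int\big(W(|x|)-W(1)\big)\,d(\mu-\mu_0)$, where
\[
W(r)=\frac{\ell(a)}rf_n(a_r)-H\int_{a_r}^\infty f_n(s)\,ds,\qquad a_r=\frac a2\Big(r+\frac1r\Big).
\]
Let $W_\infty(r)=\phi(a_r)/r-a\Phi(a_r)$. As $n\to\infty$, $W-W_\infty$ tends to $0$ uniformly on $[\frac12,\infty)$ and in $C^1([\frac12,2])$, uniformly in $a$. Differentiation shows that
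\begin{equation}\label{gauss}
\phi(s)-a\Phi(s)\le\phi(a)-a\Phi(a)=W_\infty(1)\qquad\text{for all }s\in\R .
\end{equation}
Hence $W_\infty(r)\le W_\infty(1)/r$ for $r\ge1$. Also $W_\infty(1)>0$ and $W_\infty'(1)=-\phi(a)$. So there are $c,\delta>0$ such that, for large $n$,
\[
W(r)-W(1)\le-c\Big(1-\frac1r\Big)\ \text{ if }r\ge1,\qquad
W(r)-W(1)\ge c\Big(\frac1r-1\Big)\ \text{ if }1-\delta\le r\le1 .
\]
Moreover $W(r)-W(1)\ge-C$ for all $r>0$. The integral of $(\frac1r-1)r^{n-1}$ over $(1-\delta,1)$ is of order $n^{-2}$, while the integral of $r^{n-2}$ over $(0,1-\delta)$ is exponentially small. Thus, for every $\rho\in[0,1]$,
\[
\int_\rho^1\big(W(r)-W(1)\big)r^{n-1}dr\ge\frac c2\int_\rho^1\Big(\frac1r-1\Big)r^{n-1}dr .
\]
By \eqref{center} and convexity, $K$ contains the origin, so every ray meets $B\setminus K$ in an interval $[\rho,1)$, possibly empty. Polar coordinates and \eqref{deficit} prove the claim.

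\medskip
The two claims and Proposition \ref{fluct} prove the theorem for $g\le g_0$, where $g_0>0$ depends on $\eps$. If the theorem were false, there would therefore be a sequence of convex sets with $n\to\infty$, $g\ge g_0$, $\theta\to\Phi(a_*)$ for some $a_*\ge0$, and
\begin{equation}\label{contra}
\liminf\frac{\mathcal P_\theta(K)}{\sqrt n\,\omega_n}\ge\phi(a_*).
\end{equation}
We exclude this by means of flat fences, following Sudakov's argument on typical marginals \cite{Su}.

Let $Y=X-\E X$ and $Y'=X'-\E X'$, and let $\tilde p_u$ be the density of $\sqrt n\,Y\cdot u$. By \eqref{contra}, its value at the upper $\theta$-quantile is at least $\phi(a_*)-o(1)$, for every $u$. A log-concave density $p$ on $\R$ has variance at most $(\sup p)^{-2}$ (see \cite[Lemma 5.5]{LV}). Hence $\E(Y\cdot u)^2\le C/n$ for all $u$, so that $\E|Y|^2\le C$ and $\E(Y\cdot Y')^2\le C/n$.

Along a subsequence, $|Y|$ converges in law to a finite random variable $\rho$. We have $\rho\ge1$, because a ball of radius $r$ has $\mu$-measure at most $r^n$. Then $|Y-Y'|^2$ converges in law to the sum of two independent copies of $\rho^2$. The characteristic function of $\sqrt n\,Y\cdot u$ at $\zeta$ has mean $\E j_n(\zeta|Y|)$ and mean square modulus $\E j_n(\zeta|Y-Y'|)$ with respect to $\sigma$. By \eqref{jn} it therefore converges in $L^2(\sigma)$ to $\E e^{-\zeta^2\rho^2/2}$.

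By \eqref{decay} and Fourier inversion, we can choose directions $u$ for which $\tilde p_u(s)\to\E[\phi(s/\rho)/\rho]$ uniformly in $s$. The upper $\theta$-quantiles then converge to the number $s_*$ such that $\E\Phi(s_*/\rho)=\Phi(a_*)$. Using \eqref{contra}, and \eqref{gauss} with $a=a_*$, we obtain
\[
\phi(a_*)\le\E\big[\phi(s_*/\rho)/\rho\big]\le\E\phi(s_*/\rho)\le\phi(a_*).
\]
So $\rho=1$ almost surely, and $|X-X'|\to\sqrt2$ in probability. Lemma \ref{shell} contradicts $g\ge g_0$. \qed

\section{Corollaries and remarks}\label{last}

\begin{proof}[Proof of Corollary \ref{cor}]
For $\alpha\le1$ we have $\gamma_\alpha(\Omega)\le\gamma_1(\Omega)(|\Omega|/2)^{1-\alpha}$, and by Proposition \ref{ball} equality holds for a ball. This reduces the planar statement to Theorem \ref{plane}. For $n\ge n_0$, Theorem \ref{high} provides a bisecting hyperplane section of measure at most $(1-c\D(\Omega))\omega_{n-1}r^{n-1}$. Hence $\gamma_\alpha(\Omega)\le(1-c\D(\Omega))\gamma_\alpha(\Omega^\sharp)$, and \eqref{asym} settles the case of equality.
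\end{proof}

\begin{remark}
In the plane, $\gamma_{1/2}$ is the best constant in the Poincar\'e--Sobolev inequality normalized by the median (see \cite{EFKNT}). Thus Theorem \ref{mean} and Corollary \ref{cor} remove the convexity assumption from all three inequalities of \cite[Corollary 1.2]{EFKNT}, the eigenvalue of the $1$-Laplacian being defined as in \cite{MSS}.
\end{remark}

\begin{remark}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain which is not a disc. By Theorem \ref{plane} and the convergence of eigenvalues proved in \cite{MSS}, the first nontrivial Neumann eigenvalue of the $p$-Laplacian is smaller on $\Omega$ than on $\Omega^\sharp$ for all $p$ in some interval $[1,p_\Omega)$.
\end{remark}

\begin{remark}
On a nonconvex plane set the infimum defining $\gamma_1$ need not be attained by a bisection \cite{MSS}. Theorem \ref{plane} therefore does not decide whether $\mathcal P_{1/2}(\Omega)\le\mathcal P_{1/2}(\Omega^\sharp)$ for every plane open set. For $n\ge n_0$ this stronger inequality is contained in Theorem \ref{high}.
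\end{remark}

\end{document}
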